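\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{context}[equation]{Context}
\newtheorem{notation}[equation]{Notation}
\newcommand\bB{{\mathbf B}}\newcommand\bG{{\mathbf G}}
\newcommand\bH{{\mathbf H}}\newcommand\bQ{{\mathbf Q}}
\newcommand\bS{{\mathbf S}}\newcommand\bT{{\mathbf T}}
\newcommand\bU{{\mathbf U}}\newcommand\bX{{\mathbf X}}
\newcommand\bY{{\mathbf Y}}\newcommand\bZ{{\mathbf Z}}
\newcommand\BA{{\mathbb A}}\newcommand\BF{{\mathbb F}}
\newcommand\BV{{\mathbb V}}\newcommand\BZ{{\mathbb Z}}
\newcommand\Gm{{\mathbb G_m}}
\newcommand\CA{{\mathcal A}}\newcommand\CC{{\mathcal C}}
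\newcommand\CH{{\mathcal H}}\newcommand\CK{{\mathcal K}}
\newcommand\CL{{\mathcal L}}\newcommand\CO{{\mathcal O}}
\newcommand\CP{{\mathcal P}}\newcommand\CS{{\mathcal S}}
\newcommand\CT{{\mathcal T}}
\newcommand\tW{{\widetilde W}}
\newcommand\inv{^{-1}}
\newcommand\genby[1]{\langle#1\rangle}
\DeclareMathOperator\Hom{Hom}\DeclareMathOperator\End{End}
\DeclareMathOperator\Ind{Ind}\DeclareMathOperator\ch{ch}
\newcommand\RG{\mathrm R\Gamma}
\newcommand\Id{\mathrm{Id}}\newcommand\pr{\mathrm{pr}}
\newcommand\GL{\mathrm{GL}}\newcommand\SL{\mathrm{SL}}
\newcommand\SO{\mathrm{SO}}\newcommand\Sp{\mathrm{Sp}}
\newcommand\Orth{\mathrm O}

\title{Jordan decomposition of quasi-isolated blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that, in non-defining characteristic, every block of a finite
reductive group is Morita equivalent to a unipotent block of a possibly
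disconnected reductive group. There is no condition on the primes, on the
center or on the semisimple label, and the result holds also for extensions
by graph and field automorphisms.
\end{abstract}
\maketitle

\section*{Introduction}
This paper reduces the modular representation theory of finite reductive
groups, in non-defining characteristic, to that of unipotent blocks.

Let $\bG$ be a connected reductive group over $\overline\BF_p$ with a
Steinberg endomorphism $F$, and let $(\bG^*,F)$ be dual to $(\bG,F)$. Let
$\ell\ne p$ be a prime, $\CO$ the ring of Witt vectors of
$\BF=\overline\BF_\ell$, and $K$ its field of fractions. By \cite{BM}, the
algebra $\CO\bG^F$ is the product of algebras $\CO\bG^Fe_s$, indexed by the
classes of semisimple $\ell'$-elements $s$ of $\bG^{*F}$. The blocks in $e_1$
are the \emph{unipotent} ones.

Lusztig's Jordan decomposition \cite{Lu} matches the characters labelled by
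$s$ with unipotent characters of $C_{\bG^*}(s)^F$. The problem of lifting it
to a Morita equivalence goes back to Brou\'e \cite{Br}. Bonnaf\'e and Rouquier
\cite{BR} solved it when $C_{\bG^*}(s)$ is a Levi subgroup, and reduced the
general case to quasi-isolated elements. These were classified in \cite{Bo},
and for disconnected groups by Digne and Michel \cite{DM}. The reduction was
pushed towards isolated elements in \cite{BDR} and made compatible with
automorphisms in \cite{Ru}. All these equivalences come from a Levi subgroup
containing $C^0_{\bG^*}(s)$, so they give nothing when $s$ is isolated.
Numerical evidence for the general case is in \cite{En}. We settle it for
every $s$.

\begin{mainthm}
Let $(\bH,F)$ be dual to $(C^0_{\bG^*}(s),F)$, and let
$A(s)=C_{\bG^*}(s)/C^0_{\bG^*}(s)$ act on $\bH$ preserving a pinning. There is
a Morita equivalence
$$\CO\bG^Fe_s\ \sim\ \CO[\bH^F\rtimes A(s)^F]\,e_1,$$
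which is compatible with Deligne--Lusztig characters.
\end{mainthm}

This is the connected case of Theorem \ref{main}, which treats
$\bG^F\rtimes\overline\Gamma$ for any group $\overline\Gamma$ of graph and
field automorphisms, of order divisible by $\ell$ or not. No twisted group
algebra occurs.

The first section is algebraic. We define \emph{traces} on a category $\CS$ of
Soergel bimodules, and show that the traces attached to $s$ only depend on
the root datum of $\bH$ and on some of its automorphisms.

In the second section we realize $\CS$ by \'etale sheaves on a disconnected
group in which $F$ is an element.

In the third section we prove that representations of
$\bG^F\rtimes\overline\Gamma$ over $\CO$ are the same thing as traces on $\CS$
(Theorem \ref{modules=traces}).

The last section deduces the Jordan decomposition and some consequences. For
instance, the unipotent blocks of $\Sp_{2r}(q)$ and $\SO_{2r+1}(q)$ are Morita
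equivalent for all odd $\ell$. We end with explicit quasi-isolated cases,
where the groups $\bH\rtimes A(s)$ are centralizers computed in \cite{DM}.

The method has several sources. Lusztig and Yun \cite{LY} derived a Jordan
decomposition in characteristic $0$ from an endoscopic equivalence of Hecke
categories; modular forms of the latter are in \cite{Sa,DLYZ}. The functor
$\BV$ of Section 2 is Soergel's, in the Whittaker form of \cite{BY} and the
multiplicative form of \cite{BeR}. Cofree monodromic sheaves are used in
\cite{Zh,DLYZ}. For connected groups, Eteve \cite{Et1,Et2} and Zhu \cite{Zh}
identified the derived category of $\bG^F$ with an $\infty$-categorical trace,
and showed that tilting sheaves give projective modules; see also \cite{Et3}
for a generic form of the unipotent category. Theorem \ref{modules=traces} is
an abelian counterpart of their results, extended to disconnected groups and
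field automorphisms. We prove what we need of these theories, using only
ordinary derived categories. For ordinary characters of disconnected groups
see \cite{AM}.

We do not show that our equivalences come from splendid complexes, as those
of \cite{BDR} do. The disconnected groups we treat are the semidirect products
which preserve a pinning.

\section{Bimodules and traces}
\subsection*{Pinned automorphisms}
We replace all varieties by their perfections. This does not change \'etale
sheaves, and turns bijective isogenies into isomorphisms. Let $\bT$ be a
maximal torus of a Borel subgroup $\bB=\bT\bU$ of $\bG$. We write $\Lambda$
for its cocharacter lattice, $W$ for the Weyl group and
$\Sigma\supset\Sigma^+$ for the roots. We fix a pinning $(x_{\pm\alpha})$,
where $\alpha$ runs over the simple roots.

An automorphism of $\bG$ is \emph{pinned} if it stabilizes $\bT$ and $\bB$ and
maps each $x_{\pm\alpha}(z)$ to some $x_{\pm\alpha'}(z^{q_\alpha})$, with
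$q_\alpha\in p^\BZ$. By the isogeny theorem \cite[9.6]{Sp}, the pinned
automorphisms identify with the automorphisms of $\Lambda[1/p]$ which permute
the simple reflections and, up to powers of $p$, the simple coroots. Every
Steinberg endomorphism is pinned for a suitable pinning.

\begin{context}\label{context}
$\Gamma$ is a group acting on $\bG$ by pinned automorphisms, and $F$ is a
central element of $\Gamma$ which acts as a Steinberg endomorphism. We assume
that $\overline\Gamma=\Gamma/\genby F$ is finite, and we put
$$\bG\Gamma=\bG\rtimes\Gamma,\qquad \tW=W\rtimes\Gamma,\qquad
G=\bG^F\rtimes\overline\Gamma.$$
\end{context}
We extend the length by $l(w\gamma)=l(w)$, and let $\tW$ permute $\Sigma$ by
ignoring powers of $p$.

\subsection*{The category $\CS$}
Fix $n$ prime to $\ell p$ and divisible by $|\bT^\phi|_{\ell'}$ for all
$\phi\in WF$. Let
$$\Pi=\Lambda\otimes(\BZ_\ell\times\BZ/n)=\Pi_\ell\times\Pi_{\ell'},\qquad
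R=\CO[[\Pi]].$$
We write $\Pi$ multiplicatively, and $[\lambda]$ for the image of
$\lambda\in\Lambda$. The ring $R$ is the product of regular local rings
$R1_\theta\simeq\CO[[\Pi_\ell]]$, indexed by the characters
$\theta:\Pi/\Pi_\ell\to\CO^\times$. For $\alpha\in\Sigma$, the element
$a_\alpha=1-[\alpha^\vee]$ is not a zero divisor.

For $w\in\tW$ and $\alpha\in\Sigma$ we define sub-bimodules of the skew group
ring $R\rtimes\tW$ by
$$R_w=Rw,\qquad B_\alpha=\{f+gs_\alpha\mid f,g\in R,\ f-g\in a_\alpha R\}.$$
Tensor products over $R$ are denoted by juxtaposition. We have
$R_wB_\alpha\simeq B_{w\alpha}R_w$. Since $W$ is faithful on $\Pi_\ell$,
\begin{equation}\label{disjoint}
\Hom(R_v,R_w)=0\quad\text{if $v\ne w$ and $Wv=Ww$.}
\end{equation}
For $\gamma\in\Gamma$, let $\CS_\gamma$ be the category of direct summands of
finite sums of bimodules $B_{\alpha_1}\cdots B_{\alpha_k}R_\gamma$, with the
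$\alpha_i$ simple. These form a monoidal category
$\CS=\bigoplus_\gamma\CS_\gamma$, graded by $\Gamma$.

\begin{lemma}\label{Balpha}
A bimodule $M$ is isomorphic to $B_\alpha$ if and only if there are exact
sequences
$$0\to R\xrightarrow iM\xrightarrow{\pi'}R_{s_\alpha}\to0,\qquad
0\to R_{s_\alpha}\to M\xrightarrow\pi R\to0$$
with $\pi i=a_\alpha$. For $X\in\CS_\gamma$, the dual
$X^\vee=\Hom_{-R}(X,R)$ lies in $\CS_{\gamma\inv}$.
\end{lemma}
\begin{proof}
The two projections of $B_\alpha$ give such sequences. Conversely,
$(\pi,\pi')$ embeds $M$ in $R\oplus R_{s_\alpha}$. The image projects onto
both factors and meets the first in $a_\alpha R$. It is thus the fibre product
along an isomorphism $R/a_\alpha R\simeq R_{s_\alpha}/a_\alpha R_{s_\alpha}$.
This isomorphism is given by a unit of $R/a_\alpha R$, which lifts to a unit
of $R$; so $M\simeq B_\alpha$. The criterion is self-dual, whence the last
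assertion.
\end{proof}

\subsection*{Traces}
The following is a graded form of Ponto's shadows \cite{Po}.
\begin{definition}\label{trace}
A \emph{trace} on $(\CS,F)$ is an $\CO$-linear functor $\tau$ from $\CS_F$ to
$\CO$-modules, with natural isomorphisms $c_{X,Y}:\tau(XY)\to\tau(YX)$ for
homogeneous $X,Y$ of total degree $F$, such that
$$c_{XY,Z}=c_{Y,ZX}\circ c_{X,YZ}\quad\text{and}\quad
c_{Y,X}\circ c_{X,Y}=\Id.$$
A morphism of traces is a natural transformation commuting with the $c_{X,Y}$.
\end{definition}

\begin{lemma}\label{formal}
Let $\tau$ be a trace and $A\in\CS_F$.
\begin{enumerate}
\item We have $c_{R,A}=c_{A,R}=\Id$. The left and right actions of $R$ on $A$
induce the same action on $\tau(A)$.
\item There is $N>0$ such that $(y^N-1)^N$ kills $\tau(A)$ for all
$y\in\Pi_\ell$.
\item For a morphism $h:YX\to X'Y'$ of $\CS_F$ there are morphisms $h_1,h_2$,
independent of $\tau$, such that
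$c_{X',Y'}\,\tau(h)\,c_{X,Y}=\tau(h_2)\,c_{XX',Y'X^\vee}\,\tau(h_1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first axiom shows that $c_{R,A}$ is idempotent, so it is the identity. The
rest of (1) follows from the second axiom and from naturality in $R$.

For (2), we may assume that $A$ is filtered by bimodules $R_{\phi_i}$ with
$\phi_i\in WF$. For any $y_i\in\Pi$, the product of the operators
$m\mapsto\phi_i(y_i)m-my_i$ kills $A$. By (1), the element
$\prod_i(\phi_i(y_i)y_i\inv-1)$ kills $\tau(A)$. Since $(\phi_i-1)\Pi_\ell$ has
finite index in $\Pi_\ell$, we get (2).

For (3), write $h=(X'Y'\mathrm{ev})\circ(h'X)$, with $h':Y\to X'Y'X^\vee$ and
$\mathrm{ev}:X^\vee X\to R$. By naturality and the first axiom, we may take
$h_1=Xh'$ and $h_2=Y'\mathrm{ev}X'$.
\end{proof}

\subsection*{Localization at a character}
Let $\Sigma_\theta=\{\alpha\in\Sigma\mid\theta([\alpha^\vee])=1\}$. This is a
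root system, with positive roots $\Sigma_\theta^+=\Sigma_\theta\cap\Sigma^+$.
Its Weyl group $W^0(\theta)$ fixes $\theta$. We say that $x\in\tW$ is
\emph{$\theta$-positive} if $x\Sigma_\theta^+=\Sigma^+_{x\theta}$. Each coset
$xW^0(\theta)$ has exactly one such element. For such an $x$, let
$\CS(x,\theta)$ be the category of summands of finite sums of bimodules
$R_xB_{\beta_1}\cdots B_{\beta_k}1_\theta$, with the $\beta_i$ simple
\emph{in $\Sigma_\theta$}.

\begin{lemma}\label{endoscopy}
$\CS_\gamma$ is the direct sum of the categories $\CS(x,\theta)$, over all
$\theta$ and all $\theta$-positive $x\in W\gamma$.
\end{lemma}
\begin{proof}
If $\alpha$ is simple and not in $\Sigma_\theta$, then $s_\alpha$ is
$\theta$-positive and $a_\alpha$ is invertible in $R1_\theta$, so that
\begin{equation}\label{split}
B_\alpha1_\theta=R1_\theta\oplus R_{s_\alpha}1_\theta.
\end{equation}
Let $x$ be $\theta$-positive with $l(x)>0$, and let $\alpha$ be simple with
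$x\alpha<0$. Then $\alpha\notin\Sigma_\theta$, and $xs_\alpha$ is shorter and
$s_\alpha\theta$-positive. By induction, $R_x1_\theta\in\CS$.

Let $\beta$ be simple in $\Sigma_\theta$ but not in $\Sigma$, and let $\alpha$
be simple with $\genby{\beta,\alpha^\vee}>0$. Then
$\alpha\notin\Sigma_\theta$, since otherwise $\alpha$ would be another simple
root of $\Sigma_\theta$. So $s_\alpha\beta$ is simple in
$\Sigma_{s_\alpha\theta}$, and it has smaller height. By induction,
$B_\beta1_\theta\simeq R_{s_\alpha}B_{s_\alpha\beta}R_{s_\alpha}1_\theta$ is in
$\CS$. Thus $\CS(x,\theta)\subset\CS_\gamma$.

Conversely, the sum of all the $\CS(x,\theta)$ contains the $R_\gamma$. It is
stable under left multiplication by $B_\alpha$ for $\alpha$ simple. Indeed, if
$\alpha\notin\Sigma_{x\theta}$ we use (\ref{split}). Otherwise $x\inv\alpha$ is
simple in $\Sigma_\theta$, and $B_\alpha R_x\simeq R_xB_{x\inv\alpha}$. The sum
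is direct by (\ref{disjoint}).
\end{proof}

\begin{notation}\label{pairs}
A \emph{pair} is a couple $(\theta,\phi)$ where $\phi\in WF$ fixes $\theta$ and
is $\theta$-positive. Its \emph{class} is the set of pairs
$(x\theta,x\phi x\inv)$ with $x\in\tW$ $\theta$-positive. Let
$\Gamma_{\theta,\phi}$ be the group of $\theta$-positive elements of $\tW$ which
fix $\theta$ and commute with $\phi$, and put
$$\CS^{\theta,\phi}=\bigoplus_{x\in\Gamma_{\theta,\phi}}\CS(x,\theta).$$
This is a monoidal category of $\CO[[\Pi_\ell]]$-bimodules, graded by
$\Gamma_{\theta,\phi}$. So Definition \ref{trace} applies to
$(\CS^{\theta,\phi},\phi)$.
\end{notation}

By Lemma \ref{formal}(1), a trace vanishes on $\CS(x,\theta)$ unless
$(\theta,x)$ is a pair. We say that it is \emph{supported} on a class $\CC$ if
it vanishes unless $(\theta,x)\in\CC$.

\begin{proposition}\label{local}
Restriction is an equivalence from the traces on $(\CS,F)$ supported on the
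class $\CC$ of $(\theta,\phi)$ to the traces on $(\CS^{\theta,\phi},\phi)$.
\end{proposition}
\begin{proof}
For $\omega\in\CC$ choose a $\theta$-positive $x_\omega$ carrying
$(\theta,\phi)$ to $\omega$, with $x_{(\theta,\phi)}=1$. Put
$T_\omega=R_{x_\omega}1_\theta$ and $T_\omega\inv=1_\theta R_{x_\omega\inv}$.

Let $X\in\CS(x,\theta_1)$ and $Y\in\CS(y,\theta_2)$, with $xy\in WF$. A trace
supported on $\CC$ kills both $XY$ and $YX$, unless $x\theta_1=\theta_2$ and
$\omega=(\theta_2,xy)$, $\omega'=(\theta_1,yx)$ both lie in $\CC$. In that case
$X^\natural=T_\omega\inv XT_{\omega'}$ and
$Y^\natural=T_{\omega'}\inv YT_\omega$ are in $\CS^{\theta,\phi}$.

Given a trace $(\tau',c')$ on $\CS^{\theta,\phi}$, put
$\tau(A)=\tau'(T_\omega\inv AT_\omega)$ on the summand of $\CS_F$ indexed by
$\omega$, and $c_{X,Y}=c'_{X^\natural,Y^\natural}$. The operation $\natural$ is
a transport of structure along ring isomorphisms, so it is compatible with
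tensor products. Thus $\tau$ is a trace extending $\tau'$.

Conversely, let $\tau$ be supported on $\CC$. The maps
$$c_{T_\omega\inv,AT_\omega}:\tau(T_\omega\inv AT_\omega)\to\tau(A)$$
identify $\tau$ with the extension of its restriction. They form a morphism of
traces, since by the first axiom both composites
$\tau(X^\natural Y^\natural)\to\tau(YX)$ are equal to
$c_{T_\omega\inv X,YT_\omega}$.
\end{proof}

\section{Sheaves on the group $\bG\Gamma$}
\subsection*{Monodromy}
Let $D(\bX)$ be the derived category of bounded complexes of \'etale sheaves of
$\CO$-modules on $\bX$ with $\ell$-primary torsion cohomology. Functors are
derived and Tate twists are dropped. We use base change and Poincar\'e
duality \cite{SGA4}, and the finiteness theorem and K\"unneth formula for
direct images over a field \cite[Th.\ finitude]{SGA45}. We pass from finite
coefficients to torsion sheaves by direct limits. Put $E=K/\CO$, so that
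$E\otimes E=E[1]$.

Let $\bS$ be a connected solvable group with unipotent radical $\bS_u$. Let
$\rho:\widetilde\bS\to\bS$ be the pull-back of the projective limit of the
coverings $t\mapsto t^{n\ell^i}$ of $\bS/\bS_u$. This is functorial in $\bS$. A
choice of roots of unity identifies the kernel of $\widetilde\bT\to\bT$ with
$\Pi$. Cohomology of positive degree dies in the limit, so
$\pr_*\pr^*=\Id$ for any projection $\pr:\widetilde\bS\times\bX\to\bX$.

Suppose that $\bS$ acts on $\bX$, and let $a:\widetilde\bS\times\bX\to\bX$ be
the action. We call $M\in D(\bX)$ \emph{monodromic} if $a^*M\simeq\pr^*M$.
Since $\pr^*$ is fully faithful, these complexes form a thick subcategory
stable under truncation. For the same reason there is a unique such
isomorphism which is the identity on $1\times\bX$. Its restriction to
$\ker\rho$ is an action on $M$, the \emph{monodromy}. It commutes with all
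morphisms, and is trivial if $\bS$ acts trivially. Monodromic complexes and
their monodromy are preserved by $\boxtimes$, by restriction along
homomorphisms, and by $f^*,f_!,f_*$ for equivariant $f$. On a torsor under a
unipotent group, they are the complexes which come from the base.

The next lemma is essentially Verdier's \cite{Ve}.
\begin{lemma}\label{!=*}
Let $\pi:\bX\to\bX'$ be an $\bS$-torsor and $M\in D(\bX)$ be monodromic.
\begin{enumerate}
\item If $\bS=\Gm$, and $j$ is the inclusion in the associated line bundle
$\bar\pi$, then $\bar\pi_*j_!M=0$.
\item There is a functorial isomorphism
$\pi_!M\simeq\pi_*M[-\dim\bS-\dim\bS_u]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we may assume that $M$ is a sheaf and $\bX=\Gm\times\bX'$. If $\zeta$ is
a topological generator of the group of the covering $\rho$, the sequence
$$0\to M\to\rho_*\rho^*M\xrightarrow{\zeta-1}\rho_*\rho^*M\to0$$
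is exact, and $\rho^*M$ comes from a sheaf $M'$ on $\bX'$. The power maps
extend to finite maps of $\BA^1$. So we are reduced to
$\bar\pi_*j_!\pi^*M'=0$, which follows from $\bar\pi_*\bar\pi^*M'=M'$.

Assertion (2) is clear for unipotent $\bS$, so by induction we may take
$\bS=\Gm$. Complete $\bX$ to a $\mathbb P^1$-bundle. By (1), the extension of
$M$ by $!$ along one of the two added sections and by $*$ along the other has
direct image $0$. Let $M_\infty$ be the restriction to the section $\infty$ of
the $*$-extension of $M$. The localization triangles at $\infty$ give
$\pi_!M\simeq M_\infty[-1]$ and $\pi_*M\simeq M_\infty$.
\end{proof}

The monodromic sheaves on $\bT$ are the sheaves $\underline M$ attached to the
discrete torsion $\CO[\Pi]$-modules $M$. Let $\CL=\rho_*E=\underline I$, where
$I$ is the module of locally constant functions $\Pi\to E$. It is the
injective hull of the sum of the simple $R$-modules. By adjunction,
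\begin{equation}\label{EndL}
\Hom^\bullet(\CL,\CL)=\Hom_\CO(I,E)=R,
\end{equation}
in degree $0$, with $\Pi\subset R$ acting by monodromy. Up to isomorphism,
$\CL$ is invariant under translations and automorphisms of $\bT$. Note also
that an $\CO$-algebra endomorphism of $R$ which fixes $\Pi$ pointwise preserves
the radical, hence is continuous, hence is the identity.

\subsection*{Standard and tilting objects}
We write $X*Y=m_!(X\boxtimes Y)$, where $m$ is the multiplication of
$\bG\Gamma$. Put $b=\dim\bB+\dim\bU$. On each component, $m$ is the composite
of a $\bB$-torsor, for the action $(x,y)\mapsto(xg\inv,gy)$, and of a proper
map. Lemma \ref{!=*} gives
\begin{equation}\label{m!=m*}
m_!M\simeq m_*M[-b]\quad\text{if $M$ is monodromic for this action.}
\end{equation}
For $w\in\tW$, let $j_w$ be the inclusion of $\bG_w=\bU\dot w\bT\bU$, and let
$t_w:\bG_w\to\bT$ be the projection to the factor $\bT$. We put
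$\CL_w=t_w^*\CL$ and
$$\Delta_w=j_{w!}\CL_w[l(w)+b-1],\qquad\nabla_w=j_{w*}\CL_w[l(w)+b-1].$$
These are monodromic for $\bB$ on both sides. The left monodromy of $y\in\Pi$
is the right monodromy of $w\inv(y)$. By (\ref{EndL}),
\begin{equation}\label{orth}
\Hom(\Delta_v,\nabla_w[i])=R\ \text{ if $v=w$ and $i=0$, and is $0$ otherwise.}
\end{equation}
If $s=s_\alpha$ is a simple reflection, a computation in $\SL_2$ shows that,
for a suitable $\dot s$,
\begin{equation}\label{SL2}
t_s(x_{-\alpha}(z)g)=\alpha^\vee(z)t_1(g)\qquad(z\ne0,\ g\in\bB).
\end{equation}

\begin{lemma}\label{braid}
If $l(vw)=l(v)+l(w)$ then $\Delta_v*\Delta_w\simeq\Delta_{vw}$ and
$\nabla_v*\nabla_w\simeq\nabla_{vw}$. For all $w$ we have
$\Delta_w*\nabla_{w\inv}\simeq\Delta_1\simeq\nabla_{w\inv}*\Delta_w$.
\end{lemma}
\begin{proof}
The multiplication of $\widetilde\bT$ is isomorphic to a projection, so
$m_*(\CL\boxtimes\CL)\simeq\CL[1]$ on $\bT$. If lengths add, the map
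$\bG_v\times^\bU\bG_w\to\bG_{vw}$ is the pull-back by $t_{vw}$ of a translate
of $(t,t')\mapsto w\inv(t)t'$. Thus
$m_*(\CL_v\boxtimes\CL_w)\simeq\CL_{vw}[1]$. The first assertion follows by
Lemma \ref{!=*}, (\ref{m!=m*}) and the K\"unneth formula.

Using $g\mapsto g\inv$, it remains to compute $\Delta_s*\nabla_s$ for a simple
reflection $s=s_\alpha$. It is supported on $\bB\cup\bG_s$.

Its stalk at $\dot s$ is the compactly supported cohomology of a complex on
$\bG_s=\{x_\alpha(z)\dot sg\}\simeq\BA^1\times\bB$. By (\ref{SL2}), this complex
is the $*$-extension from $\Gm\times\bB$ of a complex monodromic for
$\Gm\times\bB$. By Lemma \ref{!=*}(2), its direct image with compact support on
$\BA^1$ is the $*$-extension of a monodromic complex on $\Gm$. So the stalk
vanishes, by Lemma \ref{!=*}(1) at $\infty$. Hence $\Delta_s*\nabla_s$ vanishes
on $\bG_s$.

Over $g\in\bB$ we integrate over the pairs $(x,x\inv g)$ with $x\in\bG_s$. Up to
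a constant, $t_s(x\inv g)=s(t_s(x))\inv t_1(g)$, and the fibres of $t_s$ are
affine spaces of dimension $\dim\bU+1$. The computation on $\bT$ then gives
$\CL_1[2b+1-b-2]=\Delta_1$.
\end{proof}

\begin{lemma}\label{Xi}
For a simple reflection $s=s_\alpha$ there are an object $\Xi_s$ and triangles
$$\Delta_1\to\Xi_s\to\nabla_s,\qquad\Delta_s\to\Xi_s\to\Delta_1,$$
such that the composite $\Delta_1\to\Xi_s\to\Delta_1$ is $a_\alpha$.
\end{lemma}
\begin{proof}
By (\ref{SL2}), $\CL_s$ is tame along $\bB$, and a generator of tame inertia
acts by $[\alpha^\vee]$. Since $a_\alpha$ is surjective on $I$, the complex
$j_{s*}\CL_s$ is a sheaf, whose restriction to $\bB$ is
$\ker(a_\alpha\mid\CL_1)$. Let $\Xi_s[1-b]$ be the cone of the resulting map
$j_{s*}\CL_s\to\CL_1$. This gives the first triangle. The restriction of the
cone to $\bB$ is $\CL_1/\ker a_\alpha$, which $a_\alpha$ identifies with
$\CL_1$. This gives the second.
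\end{proof}

We call \emph{word} a convolution product of objects $\Xi_s$ and
$\Delta_\gamma=\nabla_\gamma$, with $\gamma\in\Gamma$. Let $\CT_\gamma$ be the
category of summands of finite sums of words supported on $\bG\gamma$, and let
$\CT=\bigoplus\CT_\gamma$. An object is \emph{$\Delta$-filtered} if it is an
iterated extension of objects $\Delta_w$, and likewise for $\nabla$.

\begin{lemma}\label{tilting}~
\begin{enumerate}
\item If $X$ is a word, then $X$ and $\Delta_w*X$ are $\Delta$-filtered, and $X$
and $\nabla_w*X$ are $\nabla$-filtered. Thus $\Hom(\CT,\CT[i])=0$ for $i\ne0$.
\item The words, the $\Delta_w$ and the $\nabla_w$ generate the same
triangulated category $\CH$.
\item The functor $\nabla_w*-$ is an auto-equivalence of $\CH$.
\end{enumerate}
\end{lemma}
\begin{proof}
One or the other triangle of Lemma \ref{Xi}, according to the sign of
$l(ws)-l(w)$, shows that $\Delta_w*\Xi_s$ is an extension of $\Delta_w$ and
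$\Delta_{ws}$ in some order. The same holds for $\nabla$. With (\ref{orth}) this
gives (1). The word attached to a reduced expression of $w$ involves $w$ once,
and otherwise only shorter elements. This gives (2).

For (3), by Lemma \ref{braid} it suffices to treat $\Delta_1*-$. This functor
preserves the $\Delta_w$ and the $\nabla_w$. It respects right monodromy, so it
is bijective on $\End(\Delta_w)=R$. It sends the canonical map
$\Delta_w\to\nabla_w$ to a map which is invertible on $\bG_w$, that is, to a
generator. So it is bijective on all the groups (\ref{orth}), and we conclude
by (2).
\end{proof}

\subsection*{The functor $\BV$}
Let $\bU^-$ be opposite to $\bU$. Let $\Psi$ be the Artin--Schreier local system
on $\bU^-$ attached to a non-trivial character $\BF_p\to\CO^\times$ and to the
sum of the simple root coordinates. It is invariant under $\Gamma$, since
$\Gamma$ is pinned. The group $\bG\Gamma$ acts on the right on
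$\Gamma\backslash\bG\Gamma=\bG$, so $\CH$ acts by convolution on $D(\bG)$. Put
$\CK=\Psi*\Delta_1$. This is the extension by zero of
$\Psi\boxtimes\CL_1[b-1]$ from $\bU^-\bB$, so $\Hom^\bullet(\CK,\CK)=R$.

\begin{lemma}\label{whittaker}
We have $\CK*\Delta_w\simeq\CK\simeq\CK*\nabla_w$ for all $w\in\tW$.
\end{lemma}
\begin{proof}
For $w\in\Gamma$ this is the invariance of $\Psi$ and $\CL$. By Lemma
\ref{braid}, it remains to treat $\CK*\Delta_s\simeq\Psi*\Delta_s$ for a simple
reflection $s=s_\alpha$. This complex is $(\bU^-,\Psi)$-equivariant on the left
and $\bB$-monodromic on the right. It vanishes on $\bU^-\dot v\bB$ for $v\ne1$,
since $\Psi$ is non-trivial on $\bU^-\cap\dot v\bU\dot v\inv$. By (\ref{SL2}),
its stalk at $1$, with its monodromy, is $\Phi(I)[b-1]$, where
$$\Phi(M)=\RG_c(\Gm,\psi\otimes\alpha^{\vee*}\underline M)[1]$$
and $\psi$ is a non-trivial Artin--Schreier sheaf.

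It suffices to see that $\Phi(I)\simeq I$. If $M$ is simple, then
$H^0_c=H^2_c=0$, and $H^1_c$ has dimension $1$ by the
Grothendieck--Ogg--Shafarevich formula. So $\Phi$ is an exact $R$-linear functor
on Artinian modules, which fixes the simple ones. Hence $\Phi(I)$ has the same
socle as $I$, and embeds in $I$. The submodules of $\Phi(I)$ and $I$ killed by a
given power of the radical have the same length, so this embedding is onto.
\end{proof}

Put $\BV(X)=\Hom(\CK,\CK*X)$. This is an $R$-bimodule, where $R$ acts on the
left through the second $\CK$ and on the right through the first.

\begin{proposition}\label{soergel}
$\BV$ is an equivalence $\CT\simeq\CS$ of graded categories, compatible with
the products and their associativity. It takes left and right monodromy to
left and right multiplication.
\end{proposition}
\begin{proof}
The action $(x,y)\mapsto(xt\inv,ty)$ of $\bT$ preserves the product. So the right
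monodromy of $\CK$ and the left monodromy of $X$ agree on $\CK*X$. The right
monodromy of $\CK*X$ is that of $X$. This gives the last assertion. With Lemma
\ref{whittaker}, it shows that $\BV(\Delta_w)\simeq R_w\simeq\BV(\nabla_w)$, and
that $\BV$ is the identity on $\End(\Delta_1)=R$.

If $X$ is $\Delta$- or $\nabla$-filtered, then $\CK*X$ is a sum of copies of
$\CK$. So $\BV$ takes triangles of such objects to short exact sequences, and
the map
$$\BV(X)\BV(Y)\to\BV(X*Y),\qquad u\otimes v\mapsto(u*Y)\circ v$$
is an isomorphism. It is clearly associative. Lemmas \ref{Balpha} and \ref{Xi}
give $\BV(\Xi_{s_\alpha})\simeq B_\alpha$.

It remains to prove that $\Hom(X,Y)\to\Hom(\BV X,\BV Y)$ is bijective for words
$X,Y$. For $\Delta$-filtered $X$ and $\nabla$-filtered $Y$, the source is exact in
each variable by (\ref{orth}), and the target is left exact. So bijectivity
passes to extensions. It holds for $(\Delta_1,\nabla_w)$ with $w\in W$, by
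(\ref{disjoint}) and (\ref{orth}). Hence it holds for
$(\Delta_1,\nabla_{w\inv}*Y)$ when $Y$ is a word of the same degree as
$w\in\tW$. By Lemmas \ref{braid} and \ref{tilting}(3) it then holds for
$(\Delta_w,Y)$, and finally for $(X,Y)$.
\end{proof}
From now on we identify $\CT$ with $\CS$.

\section{Representations as traces}
\subsection*{The trace $P$}
Let $\bZ=\genby F\backslash\bG\Gamma$, and let $\bZ_\gamma$ be the image of
$\bG\gamma$. The centralizer of $F$ in $\bG\Gamma$ is $\bG^F\rtimes\Gamma$. By
Lang's theorem, the map
$$\lambda:\bZ\to\bG F,\qquad g\mapsto g\inv Fg$$
is a $G$-torsor, and each $\bZ_\gamma$ is a $\bG^F$-torsor. For $A\in D(\bG F)$
we put
$$\ch(A)=\RG_c(\bZ,\lambda^*A),\qquad P(A)=\mathrm R\Hom_\CO(E,\ch A)[1].$$
These are complexes of $\CO G$-modules. We define $\ch_\gamma$ and $P_\gamma$ in
the same way from $\bZ_\gamma$, so that
$P=\bigoplus_{\gamma\in\overline\Gamma}P_\gamma=\Ind_{\bG^F}^GP_1$. The functor
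$\mathrm R\Hom_\CO(E,-)$ is fully faithful on torsion complexes, so morphisms may
be computed with either $P$ or $\ch$.

Fix $\gamma\in\Gamma$ and put $\bQ=\bG\gamma\times\bG\gamma\inv F$. Define
$m,m':\bQ\to\bG F$ by $m(x,y)=xy$ and $m'(x,y)=yx$. If $\lambda(g)=xy$ then
$\lambda(gx)=yx$. Thus $g\mapsto gx$ is an isomorphism of torsors
$m^*\bZ\simeq m'^*\bZ$; compare \cite[1.6]{DL}. It gives isomorphisms
$$c:P(m_!C)\to P(m'_!C),$$
natural in $C\in D(\bQ)$. For $C=X\boxtimes Y$ we get
$c_{X,Y}:P(X*Y)\to P(Y*X)$. The first axiom of Definition \ref{trace} holds
because $g(xy)=(gx)y$. The second holds because $gxy=Fg$, which is equal to $g$
in $\bZ$.

For $\phi\in WF$, let $\bY_\phi=\{g\bU\in\bG/\bU\mid g\inv
Fg\in\bU\dot\phi\bU\}$ be the Deligne--Lusztig variety. It is smooth of
dimension $l(\phi)$, with commuting actions of $\bG^F$ and $\bT^\phi$. The
isogeny $L:t\mapsto\phi\inv(t)\inv t$ has kernel $\bT^\phi$. By the choice of
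$n$, the covering $\rho$ factors through $L$. This gives the usual isomorphism
\cite[\S5]{DL}
\begin{equation}\label{norm}
\Pi/(\phi-1)\Pi\simeq\bT^\phi.
\end{equation}

\begin{lemma}\label{DL}
We have $P_1(\Delta_\phi)\simeq\RG_c(\bY_\phi,\CO)[l(\phi)]$. Monodromy acts
through \textup{(\ref{norm})}, up to an inversion independent of $\phi$, which
we absorb in that isomorphism. As a complex of $\CO$-modules,
$P_1(\nabla_\phi)\simeq\RG(\bY_\phi,\CO)[l(\phi)]$.
\end{lemma}
\begin{proof}
The quotient by $\bU$ of $\bZ_1\cap\lambda\inv(\bG_\phi)$ is
$\bY_\phi\times^{\bT^\phi}\bT$, and $t_\phi\circ\lambda$ is given there by $L$ on
the second factor. The pull-back of $L$ to $\widetilde\bT$ is a trivial torsor.
So $\RG(\bT,L^*\CL)=E[\bT^\phi]$, and
$\RG_c(\bT,L^*\CL)=E[\bT^\phi][-\dim\bT]$ by Lemma \ref{!=*}. Taking direct
images on $\bY_\phi/\bT^\phi$, we get
$\ch_1(\Delta_\phi)=\RG_c(\bY_\phi,E)[l(\phi)-1]$.

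The complex $\lambda^*\nabla_\phi$ is $\bB$-monodromic and $\bG/\bB$ is proper.
So $\ch_1(\nabla_\phi)\simeq\RG(\bZ_1,\lambda^*\nabla_\phi)[-b]$, and the same
computation applies.
\end{proof}

\begin{proposition}\label{projective}
For $A\in\CT_F$, the complex $P(A)$ is a finitely generated projective
$\CO G$-module in degree $0$. These modules generate the category of
$\CO G$-modules.
\end{proposition}
\begin{proof}
It suffices to treat $P_1$ and $\bG^F$. We first show, by induction on
$l(\phi)$, that $P_1(\nabla_\phi)$ lies in degrees $\le0$. By \cite{HN}, one can
pass from $\phi$ to an element of minimal length in its $W$-class by
conjugations by simple reflections which never increase the length. If $\phi$
has minimal length then $\bY_\phi$ is affine \cite{BR2}, and Artin's vanishing
theorem applies.

Suppose that $s\phi s\ne\phi$ has the same length as $\phi$. Then $s\phi$ or
$\phi s$ is shorter than $\phi$. So $c$ and Lemma \ref{braid} give
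$P_1(\nabla_\phi)\simeq P_1(\nabla_{s\phi s})$.

Suppose that $\phi'=s\phi s$ is shorter than $\phi$. Then
$P_1(\nabla_\phi)\simeq P_1(\nabla_{\phi'}*\nabla_s*\nabla_s)$. Convolving the two
triangles of Lemma \ref{Xi} with $\nabla_s$ shows that $\nabla_s*\nabla_s$ is an
extension of $\nabla_1$, $\nabla_s$ and $\nabla_s[1]$. So the induction
hypothesis applies, and the claim is proved.

By Lemma \ref{DL} and Poincar\'e duality, $\BF\otimes P_1(\Delta_\phi)$ lies in
degrees $\ge0$. By Lemma \ref{tilting}(1), $\BF\otimes P_1(A)$ lies in degree
$0$, so $P_1(A)$ is a lattice. It is a perfect complex of $\CO\bG^F$-modules,
since the stabilizers in $\bG^F$ of the points of $\bY_\phi$ are $p$-groups
(see \cite[\S3]{DL}, \cite{BR}). Hence it is projective.

The regular character is a rational combination of the characters of the
$P_1(\Delta_\phi)$ \cite[7.5]{DL}. By Lemma \ref{tilting}(2) it is a combination
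of those of the $P_1(A)$. So every indecomposable projective module occurs in
some $P_1(A)$.
\end{proof}

\subsection*{Morphisms between the modules $P(A)$}
We need a standard argument on weight structures (compare \cite{Bk}).
\begin{lemma}\label{coend}
Let $\CA$ be a full additive subcategory of an $\CO$-linear triangulated
category, $C$ an object of the thick subcategory it generates, and $h$ a linear
homological functor. Assume that $\Hom(\CA,\CA[i])$, $\Hom(\CA,C[i])$ and
$h(\CA[i])$ vanish for $i>0$. Then $h(C)$ is the quotient of
$\bigoplus_{Z\in\CA}\Hom(Z,C)\otimes h(Z)$ by the relations
$vz\otimes u=v\otimes h(z)u$, for $z$ a morphism of $\CA$.
\end{lemma}
\begin{proof}
A triangle $Z[j]\to M\to Z'[i]$ with $Z,Z'\in\CA$ and $j\ge i$ splits. So any
iterated extension $C'$ of shifts of objects of $\CA$ can be ordered by
increasing shifts. In particular there is a triangle $C'_{<0}\to C'\to
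C'_{\ge0}$, whose ends involve only negative and only non-negative shifts. If
$C$ is a summand of $C'$, the projection to $C$ kills $C'_{<0}$, so $C$ is a
summand of $C'_{\ge0}$. We may thus assume $C=C'_{\ge0}$.

There are then triangles $Z_0\to C\to C_1[1]$ and $Z_1\to C_1\to C_2[1]$, with
$Z_i\in\CA$ and $C_i$ of the same kind as $C$. The sequence
$h(Z_1)\to h(Z_0)\to h(C)\to0$ is exact. So is the same sequence for each
$\Hom(Z,-)$ with $Z\in\CA$. The lemma holds for $Z_0$ and $Z_1$ by Yoneda's
lemma, hence for $C$ by right exactness.
\end{proof}

For $A,A'\in\CT_F$, the module $\Hom_G(PA,PA')$ is the direct sum over
$\gamma\in\overline\Gamma$ of the modules
$\Hom(PA,PA')_\gamma=\Hom_{\bG^F}(P_1A,P_\gamma A')$.

\begin{proposition}\label{morphisms}
Let $\gamma\in\Gamma$. The maps $v\otimes u\mapsto P(v)\,c_{X,Y}\,P(u)$ identify
$\Hom(PA,PA')_\gamma$ with the quotient of
$$\bigoplus_{X\in\CT_\gamma,\ Y\in\CT_{\gamma\inv F}}
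\Hom(Y*X,A')\otimes_\CO\Hom(A,X*Y)$$
by the relations $(v\circ m'_!z)\otimes u=v\otimes(m_!z\circ u)$, where $z$ runs
over the morphisms $X\boxtimes Y\to X'\boxtimes Y'$ in $D(\bQ)$.
\end{proposition}
\begin{proof}
We proceed in four steps.

$\bullet$ Let $\pi_1,\pi_\gamma$ be the maps from $\bG F$ to the classifying
stack of $\bG^F$ defined by $\bZ_1$ and $\bZ_\gamma$. They are smooth, and
$\ch_\gamma=\pi_{\gamma!}$. The map $(g,g')\mapsto(g\inv g',g'^{-1}Fg)$ is an
isomorphism $\bG^F\backslash(\bG\times\bG\gamma)\simeq\bQ$. It makes
$(\bQ,m,m')$ the fibre product of $\pi_1$ and $\pi_\gamma$, for the isomorphism
of torsors $g\mapsto gx$. Put $C_0=m'^!A'=m'^*A'[2\dim\bG]$. Base change gives
$m_!C_0\simeq\pi_1^!\pi_{\gamma!}A'$. By adjunction,
\begin{equation}\label{BC}
\Hom(A,m_!C_0)\xrightarrow\sim\Hom(PA,PA')_\gamma,\qquad
u\mapsto P(\varepsilon)\,c\,P(u),
\end{equation}
where $\varepsilon:m'_!C_0\to A'$ is the counit.

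$\bullet$ Let $f:\bQ\to\bU\backslash\bQ$ be the quotient by left translations of
$x$. Put $C=f^*f_*C_0$, and let $N$ be the cone of $C\to C_0$. Then $f_*N=0$. The
complexes $X\boxtimes Y$ and $m^*A$ come from $\bU\backslash\bQ$, so they have no
non-zero morphism to a shift of $N$. In particular,
\begin{equation}\label{represent}
\Hom(X\boxtimes Y,C[i])=\Hom(Y*X,A'[i]).
\end{equation}
The complexes $C_0$, $C$ and $N$ are monodromic for $\bB\times\bB$ acting on the
right of $x$ and on the left of $y$. By (\ref{m!=m*}),
$\Hom^\bullet(A,m_!N)=\Hom^\bullet(m^*A,N[-b])=0$. So we may replace $C_0$ by $C$
in (\ref{BC}).

$\bullet$ Let $\CA$ consist of the finite sums of objects $X\boxtimes Y$. We show
that $C$ is in the thick subcategory generated by $\CA$. The map $m'$ is
invariant under $(x,y)\mapsto(ux,yu\inv)$ for $u\in\bU$. So $C$ is also
$\bU$-monodromic on the right of $y$. Its cohomology sheaves on
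$\bG_v\times\bG_w$ are therefore of the form $(t_v\times t_w)^*\underline M$, with
$M$ a discrete torsion $\CO[\Pi\times\Pi]$-module.

These modules are Artinian. To see it, let $(y_i)$ be a basis of $\Pi_\ell$, and
take successive cones of $\ell$ and of the right monodromy operators $y_i-1$.
Applied to $A'$ this gives a constructible complex, since $I$ is Artinian. By the
finiteness theorem, the same is true of $C$, for the right monodromy of $x$. Now
a discrete torsion $R$-module is Artinian as soon as its socle has finite length,
hence as soon as the kernel of one of these operators is Artinian. Descending
induction on the number of cones gives the claim.

By Matlis duality over the regular ring $\CO[[\Pi\times\Pi]]$, the sheaf
$\underline M$ has a finite resolution by summands of finite sums of
$\CL\boxtimes\CL[-1]$. Thus $C$ is in the thick subcategory generated by the
$\Delta_v\boxtimes\Delta_w$, and Lemma \ref{tilting}(2) applies.

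$\bullet$ We have $\Hom(\CA,\CA[i])=0$ for $i\ne0$, by the K\"unneth formula and
(\ref{orth}) for $\bG\times\bG$. By (\ref{represent}) and Lemma \ref{tilting}(1),
Lemma \ref{coend} applies to $C$ and $h=\Hom(A,m_!-)$. Together with (\ref{BC}),
(\ref{represent}) and the naturality of $c$, this is the proposition.
\end{proof}

The morphisms $z$ above need not be finite sums of external products. The next
lemma deals with this.
\begin{lemma}\label{complete}
For any trace $\tau$ and any $z:X\boxtimes Y\to X'\boxtimes Y'$, we have
$c_{X',Y'}\,\tau(m_!z)=\tau(m'_!z)\,c_{X,Y}$.
\end{lemma}
\begin{proof}
This holds for external products, by naturality. Let $\Pi\times\Pi$ act by the
two right monodromies, and choose $N$ as in Lemma \ref{formal}(2) for both $XY$
and $YX$. Let $J\subset\CO[\Pi\times\Pi]$ be the ideal generated by the
$(y^N-1)^N$, for $y$ in either copy of $\Pi_\ell$. Each generator kills one of
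$\tau(XY)$, $\tau(YX)$, hence kills both by naturality. So both sides of the
formula vanish for $z\in J\Hom(X\boxtimes Y,X'\boxtimes Y')$.

It remains to see that $M=JM$, where $M$ is the cokernel of
$$\Hom(X,X')\otimes\Hom(Y,Y')\to\Hom(X\boxtimes Y,X'\boxtimes Y').$$
We may assume that the four objects are words. Using $\Delta$-filtrations of
$X,Y$ and $\nabla$-filtrations of $X',Y'$, we see that $M$ has a finite filtration
by quotients of $\CO[[\Pi\times\Pi]]/\CO[\Pi\times\Pi]$. By Weierstrass division,
this last module is equal to its product with $J$.
\end{proof}

\begin{theorem}\label{modules=traces}
In Context \ref{context}, the functor $V\mapsto V\otimes_{\CO G}P(-)$ is an
equivalence from right $\CO G$-modules to traces on $(\CS,F)$.
\end{theorem}
\begin{proof}
Let $\CP$ be the category with the objects of $\CS_F$ and the morphisms
$\Hom_G(PA,PA')$. By Proposition \ref{projective}, right $\CO G$-modules are
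equivalent to linear functors from $\CP$ to $\CO$-modules. By Proposition
\ref{morphisms}, the morphisms of $\CP$ are generated by the $P(u)$ and the
$c_{X,Y}$. So our functor is fully faithful, and it remains to factor any trace
$\tau$ through $\CP$.

Let $\gamma\in\Gamma$ and $f\in\Hom(PA,PA')_\gamma$. Write
$f=\sum P(v_i)c_{X_i,Y_i}P(u_i)$ with the $X_i$ of degree $\gamma$, and put
$$\tau_\gamma(f)=\sum\tau(v_i)\,c_{X_i,Y_i}\,\tau(u_i).$$
This is well defined, by Proposition \ref{morphisms} and Lemma \ref{complete}.
Lemma \ref{formal}(3), applied to $P$ and to $\tau$, gives
$\tau_{\gamma'}(f')\tau_\gamma(f)=\tau_{\gamma\gamma'}(f'f)$. By Lemma
\ref{formal}(1) we have $\tau_1(P(u))=\tau(u)$ and $\tau_F(\Id)=c_{A,R}=\Id$.
Hence $\tau_\gamma$ only depends on the image of $\gamma$ in $\overline\Gamma$,
and the $\tau_\gamma$ define the required functor.
\end{proof}

\section{Jordan decomposition}
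\subsection*{The equivalence}
For $w\in WF$ and a character $\xi$ of $\bT^w$, let $\mathrm R_w^\bG(\xi)$ be the
Deligne--Lusztig character. By (\ref{norm}) we may write $\xi=\theta\eta$, with
$\theta$ and $\eta$ characters of $\Pi_{\ell'}$ and $\Pi_\ell$ fixed by $w$.

We recall the dictionary with the dual group (see \cite[\S5]{DL},
\cite[Ch.\ 2]{GM} and \cite{BM}). The couple $(\theta,w)$ determines a class of
semisimple $\ell'$-elements $s\in\bG^{*F}$, and the constituents of
$\mathrm R_w^\bG(\theta\eta)$ belong to $e_s$. The couples giving the same class
are the $W$-conjugates of the $(\theta,vw)$ with $v\in W^0(\theta)$. Thus the
$\Gamma$-orbits of idempotents $e_s$ correspond to the classes of pairs of
Notation \ref{pairs}. We write $e_s^\Gamma$ for the sum of the orbit of $e_s$.

Fix a pair $(\theta,\phi)$ corresponding to $s$. Let $\bH$ be the pinned connected
reductive group with maximal torus $\bT$ and positive roots $\Sigma_\theta^+$,
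with the same coroots as in $\bG$. By the isogeny theorem, $\Gamma_{\theta,\phi}$
acts on $\bH$ by pinned automorphisms. The element $\phi$ acts as a Steinberg
endomorphism, and $(\bH,\phi)$ is dual to $(C^0_{\bG^*}(s),F)$. The
$\theta$-positive elements of $W$ fixing $\theta$ form a group isomorphic to
$A(s)$. Hence there is an exact sequence
$$1\to A(s)^F\to\Gamma_{\theta,\phi}/\genby\phi\to
\mathrm{Stab}_{\overline\Gamma}(e_s)\to1.$$
So $(\bH,\Gamma_{\theta,\phi},\phi)$ is again as in Context \ref{context}, and we
may use the same $n$ for it. Its finite group is
$$H=\bH^\phi\rtimes(\Gamma_{\theta,\phi}/\genby\phi).$$

\begin{theorem}\label{main}
The $\CO$-algebras $\CO Ge_s^\Gamma$ and $\CO He_1$ are Morita equivalent. For
$v\in W^0(\theta)$ and a character $\eta$ of $\bT^{v\phi}$ of $\ell$-power order,
the equivalence matches
$$\Ind_{\bG^F}^G\mathrm R_{v\phi}^\bG(\theta\eta)\quad\text{with}\quad
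(-1)^{l(\phi)}\Ind_{\bH^\phi}^H\mathrm R_{v\phi}^\bH(\eta).$$
\end{theorem}
For $\Gamma=\genby F$ this is the theorem of the introduction.
\begin{proof}
Let $A\in\CS(\phi,\theta)$, seen as an object of $\CT$. It is a summand of a
$\Delta$-filtered object, so each $j_{w!}j_w^*A$ is a sum of copies of
$\Delta_w1_\theta$. Applying $\BV$, we see that their number $(A:w)$ is the
multiplicity of $R_w1_\theta$ in a filtration of the bimodule $A$. It does not
depend on the filtration, and it vanishes unless $w\in W^0(\theta)\phi$. By Lemma
\ref{DL}, the class of $P_1(A)$ as a representation of $\bG^F\times\Pi_\ell$ over
$\overline K$ is
\begin{equation}\label{character}
\sum_{w\in W^0(\theta)\phi}(-1)^{l(w)}(A:w)
\sum_\eta\mathrm R_w^\bG(\theta\eta)\otimes\eta.
\end{equation}
In particular $P(A)=e_s^\Gamma P(A)$. The same holds for every pair, with the
corresponding idempotent. So a module $V$ satisfies $V=Ve_s^\Gamma$ if and only
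if its trace is supported on the class of $(\theta,\phi)$. By Theorem
\ref{modules=traces} and Proposition \ref{local}, right $\CO Ge_s^\Gamma$-modules
are equivalent to traces on $(\CS^{\theta,\phi},\phi)$.

Apply this also to $(\bH,\Gamma_{\theta,\phi},\phi)$ and its pair $(1,\phi)$. For
$\beta\in\Sigma_\theta$, the element $[\beta^\vee]$ has the same image in
$R1_\theta=\CO[[\Pi_\ell]]$ as in $R1_1=\CO[[\Pi_\ell]]$. So we obtain exactly the
same graded category of $\CO[[\Pi_\ell]]$-bimodules, with the same element $\phi$.
This proves the Morita equivalence.

Let $M$ be the corresponding $(G,H)$-bimodule. By construction,
$P^\bG(A)\simeq M\otimes_{\CO H}P^\bH(A)$ naturally in $A$, hence compatibly with
$\Pi_\ell$. Take $A=B_{\beta_1}\cdots B_{\beta_k}R_\phi1_\theta$, for one reduced
expression of each element of $W^0(\theta)$. The matrix of the $(A:w)$ is
unitriangular, so we may compare (\ref{character}) for $\bG$ and for $\bH$ term by
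term. The lengths of $v$ in $W$ and in $W^0(\theta)$ have the same parity, whence
the sign.
\end{proof}

\subsection*{Consequences}
The equivalence preserves decomposition matrices, Cartan matrices and Brauer
trees. It also passes to the quasi-simple quotients of $\bG^F$, by the first item
below.

\begin{corollary}
Take $\Gamma=\genby F$.
\begin{enumerate}
\item For any $\ell$-subgroup $Z$ of $Z(\bG)^F$, the algebras $\CO[G/Z]e_s$ and
$\CO[H/Z]e_1$ are Morita equivalent.
\item If $C_{\bG^*}(s)=C_{\bG^*}(s')$, for instance if $\genby s=\genby{s'}$, then
$\CO\bG^Fe_s$ and $\CO\bG^Fe_{s'}$ are Morita equivalent.
\end{enumerate}
\end{corollary}
\begin{proof}
An element $z\in Z$ lies in $\bT$ and is central in $H$. It acts by $\eta(z)$ on
the constituents of both virtual characters of Theorem \ref{main}. These
constituents exhaust the irreducible characters of the two algebras. So $z$ acts
in the same way on both sides of $M$, which gives (1). In (2), both elements have
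the same group $H$.
\end{proof}

\begin{corollary}
Up to Morita equivalence, $\CO Ge_1$ only depends on the lattice
$\Lambda\otimes\BZ_\ell$ with its action of $(\Gamma,F)$, and on the reflections
$s_\alpha$ and sublattices $\BZ_\ell\alpha^\vee$ for $\alpha$ simple. In
particular, for odd $\ell\nmid q$, the algebras $\CO\Sp_{2r}(q)e_1$ and
$\CO\SO_{2r+1}(q)e_1$ are Morita equivalent.
\end{corollary}
\begin{proof}
These data determine $(\CS^{1,F},F)$. The coroots of $\Sp_{2r}$ and $\SO_{2r+1}$
in $\BZ^r$ agree up to factors $2$.
\end{proof}

\subsection*{Quasi-isolated blocks in types $B$, $C$, $G_2$, $F_4$ and $E_8$}
The table gives the target of Theorem \ref{main} for some quasi-isolated elements
$s$, whose order is assumed prime to $\ell p$. The last column is obtained by
dualizing the root datum of $C_{\bG^*}^0(s)$. In it, $\mu_k$ denotes a cyclic
central subgroup of order $k$ which projects onto the center of each factor.
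$$\begin{array}{|c|c|c|c|}
\hline
\bG&\text{order of }s&\text{type of }C^0_{\bG^*}(s)&\bH\rtimes A(s)\\
\hline
\Sp_{2r}&2&D_j\times B_{r-j}&\Orth_{2j}\times\Sp_{2r-2j}\\
\SO_{2r+1}&2&C_j\times C_{r-j}&\SO_{2j+1}\times\SO_{2r-2j+1}\\
G_2&2&A_1\times A_1&(\SL_2\times\SL_2)/\mu_2\\
G_2&3&A_2&\mathrm{PGL}_3\\
F_4&2&B_4&\mathrm{PSp}_8\\
F_4&2&C_3\times A_1&(\mathrm{Spin}_7\times\SL_2)/\mu_2\\
F_4&3&A_2\times A_2&(\SL_3\times\SL_3)/\mu_3\\
F_4&4&A_3\times A_1&(\SL_4\times\SL_2)/\mu_4\\
\hline
\end{array}$$
For example, let $q$ and $\ell$ be odd, and let $s\in\SO_{2r+1}(q)$ be an
involution whose $(-1)$-eigenspace has dimension $2j$ and sign $\epsilon$. Then
$$\CO\Sp_{2r}(q)e_s\ \sim\
\CO[\Orth^\epsilon_{2j}(q)\times\Sp_{2r-2j}(q)]e_1.$$
The groups of the last column all occur in \cite[\S4]{DM}, as centralizers or
connected centralizers of quasi-isolated elements in the outer cosets of
$\GL_{2r}$, $\SO_{2r+2}$, $D_4$ (triality) and $E_6$.

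Finally, the non-unipotent isolated blocks of $E_8(q)$ are Morita equivalent to
unipotent blocks of connected groups of types $D_8$, $E_7A_1$, $A_8$, $E_6A_2$,
$A_7A_1$, $D_5A_3$, $A_4A_4$ and $A_5A_2A_1$. This includes the bad primes
$\ell=2,3,5$.

\end{document}
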